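\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{claim}[lem]{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{pg}[lem]{}
\newtheorem*{remarks*}{Remarks}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}

\title{Topological reconstruction theorems for morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which continuous maps between the Zariski topological spaces of two varieties come from morphisms. The source is normal, the ground fields are arbitrary, and the image has dimension at least $2$ (at least $3$ over an algebraic extension of a finite field). Every closed continuous map is then induced by a morphism of schemes, after passing to the perfection in positive characteristic. A generic form of closedness is necessary and sufficient.

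Over uncountable fields it is enough that constructible sets have constructible images. We show that this fails over countable fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Zariski topological space $|X|$ of a curve remembers only a cardinality, but in higher dimension it can remember the whole variety. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS1} proved this for proper normal varieties of dimension at least $2$ over uncountable algebraically closed fields of characteristic $0$. In characteristic $0$, Koll\'ar \cite{Ko} treated normal projective varieties of dimension at least $4$ over any field, and of dimension $3$ over finitely generated fields; see also the book \cite{KLOS2}. Castle and O'Gorman \cite{CO} used model theory to handle quasi-projective varieties over uncountable algebraically closed fields of any characteristic. By Wiegand--Krauter \cite{WK}, reconstruction fails for surfaces over \emph{locally finite} fields, that is, algebraic extensions of finite fields.

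All of these theorems concern homeomorphisms. From the \'etale topos over an infinite finitely generated field one can recover morphisms as well, by work of Voevodsky \cite{V} and Carlson--Haine--Wolf \cite{CHW}. This contrast is noted in \cite[\S5.1]{KLOS1}, where an extension to finite \'etale maps is suggested. Here we show that the Zariski topology also recovers morphisms.

Let $X$ be normal and let $X^\perf$ be its perfection, which is $X$ itself in characteristic $0$. We call a continuous map $\phi:|X|\to|Y|$
\begin{itemize}
\item \emph{algebraic} if it takes closed points to closed points and underlies a morphism of schemes $X^\perf\to Y$;
\item \emph{constructible} if it takes constructible sets to constructible sets;
\item \emph{tame} if for every irreducible closed $S\subset X$ with $\dim\overline{\phi(S)}\geq\dim S$, the map $S\to\overline{\phi(S)}$ is closed over some dense open subset of $\overline{\phi(S)}$.
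\end{itemize}
The last two conditions are purely topological, and closed maps are tame.

\begin{mainthm}
Let $X$ be a normal variety over a field $k$ and let $Y$ be a variety over a field $k'$. Assume that $\dim Y\geq2$, and that $\dim Y\geq3$ if $k'$ is locally finite. Let $\phi:|X|\to|Y|$ be continuous with dense image.
\begin{enumerate}
\item[{\bf A}.] The map $\phi$ is algebraic if and only if it is tame. In particular, if $\phi$ is closed then it is algebraic.
\item[{\bf B}.] If $k$ is uncountable, then $\phi$ is algebraic if and only if it is constructible.
\end{enumerate}
The morphism inducing $\phi$ is unique in characteristic $0$, and unique up to a power of Frobenius in positive characteristic.
\end{mainthm}

We record two special cases.

\begin{corollary*}
\textup{(i)} Let $X$ and $Y$ be proper normal varieties over algebraic extensions of $\Q$, with $\dim Y\geq2$. Then surjective morphisms of schemes $X\to Y$ correspond bijectively to closed continuous surjections $|X|\to|Y|$.

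\textup{(ii)} If $X$ and $Y$ are as in the Main Theorem and $Y$ is normal, then every homeomorphism $|X|\to|Y|$ underlies an isomorphism $X^\perf\to Y^\perf$.
\end{corollary*}

The proof reduces everything to one property: the preimage of a pencil on $Y$ is a pencil on $X$. Section \ref{S:pencils} shows that this property forces $\phi$ to be algebraic. It reads off a field from a group action, a device familiar from model theory. Over uncountable fields the property follows by counting, as for the topological pencils of \cite{KLOS1}. Over other fields we detect it by prescribing a divisor on several closed subsets at once, a variant of Koll\'ar's linkage \cite{Ko}. This requires hypersurface sections that carry no unexpected units. We construct these in Section \ref{S:units}, using the random slicing method of Poonen--Slavov \cite{PS} and a specialization argument of Serre \cite{S}.

\begin{remarks*}\
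\begin{enumerate}
\item Part (ii) of the Corollary contains the reconstruction of $X$ from $|X|$ in the Main Theorem of \cite{KLOS1}. We know of no earlier result for maps that are not homeomorphisms. Our proofs do not use the earlier reconstruction theorems.
\item The fibers of $\phi$ may have any dimension, and no relation between $k$ and $k'$ is assumed. For a map that is not dominant, replace $Y$ by the closure of the image.
\item The dimension bounds are sharp, continuity alone does not suffice, and statement {\bf B} is false over countable fields. See Section \ref{SS:examples}.
\end{enumerate}
\end{remarks*}

\subsection{Conventions}
A variety is an integral separated scheme of finite type over a field. It is \emph{large} if it satisfies the dimension condition imposed on $Y$ in the Main Theorem. Closed subsets carry the reduced structure, and subvarieties are closed. A \emph{divisor} is a closed subset of pure codimension $1$, possibly empty. The dimension of a subset is that of its closure. ``Almost all'' means all but finitely many.

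We write $K$ and $K'$ for the function fields of $X$ and $Y$. A function is \emph{constant} if it is algebraic over the ground field, and two functions are \emph{independent} if they are algebraically independent over it. We view $f\in K'$ as a map from an open subset of $Y$ to $\A^1_{k'}$ and put $\tilde f=f\circ\phi$. A \emph{level set} of $\tilde f$ is the preimage of a closed point.

We freely use Bertini's theorems \cite[6.3]{J} and the fact that the units of a variety form a finitely generated group modulo constants \cite{R}.

\section{Recognizing morphisms from pencils}\label{S:pencils}

In this section $\phi:|X|\to|Y|$ is continuous and dominant, and $\dim Y\geq1$. If $X$ is not normal, we call $\phi$ algebraic when its composite with the normalization is algebraic.

\subsection{Some remarks on continuous maps}

A subvariety $S\subset X$ is \emph{uncontracted} if $\dim\phi(S)=\dim S$.

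\begin{lem}\label{L:enlarge}
Suppose that $\phi$ does not increase the dimension of any subvariety. Let $S\subset H$ be subvarieties with $S$ uncontracted. If $\phi(H)\not\subset\overline{\phi(S)}$, then there is an uncontracted subvariety of dimension $\dim S+1$ between $S$ and $H$. Hence $S$ lies in an uncontracted subvariety of $H$ of dimension $\dim\phi(H)$.
\end{lem}
\begin{proof}
The subvarieties of $H$ of dimension $\dim S+1$ containing $S$ have dense union. Take one that does not lie in $\phi^{-1}(\overline{\phi(S)})$.
\end{proof}

\begin{lem}\label{L:easy}
\textup{(i)} Suppose that $\phi$ is algebraic, given by $\sigma:K'\to K^\perf$. Then $\sigma(k')$ and $k$ have the same algebraic closure, and $\phi$ is tame.

\textup{(ii)} A tame map does not increase dimensions and is constructible.
\end{lem}
\begin{proof}
(i) We may assume that $X$ is normal. A nonconstant regular function takes some root of unity as a value, so it cannot lie in a subfield of $\cO(X)^\perf$. Thus $\sigma(k')\subset\bar k$. If $f\in K'$ is nonconstant then so is $\sigma f$, which therefore takes almost all values in $\bar k$. These values are algebraic over $\sigma(k')$, since closed points go to closed points. This proves the first assertion.

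It follows that $X^\perf$ is an inverse limit of $k'$-varieties along finite surjections, and the morphism to $Y$ factors through one of them. Tameness follows because a dominant generically finite morphism of $k'$-varieties is finite over a dense open set.

(ii) Specializations lift along a closed map, which gives the first assertion. Let $O$ be a dense open subset of a subvariety $H$. By Lemma \ref{L:enlarge}, there is an uncontracted $S\subset H$ of dimension $\dim\phi(H)$ through a closed point of $O$. By tameness $\phi(S)$ contains a dense open subset of $\overline{\phi(H)}$. So does $\phi(O)$, as $\phi(S\setminus O)$ has smaller dimension. Now use Noetherian induction.
\end{proof}

\begin{lem}\label{L:unique}
The morphism inducing an algebraic map is unique, up to a power of Frobenius in positive characteristic.
\end{lem}
\begin{proof}
We may assume $k=\bar k$. Let $\sigma_1,\sigma_2$ both induce $\phi$, let $f\in K'$ be nonconstant, and put $u_i=\sigma_if$. On a fixed dense open set, $Q(u_1)$ and $Q(u_2)$ have the same zeros for all $Q\in\Z[z]$. In characteristic $0$ the function $u_1-u_2$ vanishes wherever $u_1$ is an integer, so it is zero.

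In characteristic $p$, wherever $u_1$ takes a value in $\overline\F_p$, the function $u_2$ takes a conjugate value. So the image of $(u_1,u_2)$ is dense in a plane curve defined over a finite field. All but boundedly many of its $\F_{p^m}$-points lie on one of the curves $z_2=z_1^{p^n}$ with $|n|\leq m/2$. If it were not itself of this form, B\'ezout's theorem would allow it only $O(p^{m/2})$ points, contrary to the Weil bound. Hence $\sigma_2f=(\sigma_1f)^{p^{n(f)}}$. Comparing $f$, $g$ and $fg$ gives $n(f)=n(g)$ whenever $f$ and $g$ are multiplicatively independent modulo constants. So $n(f)$ does not depend on $f$, and the nonconstant functions generate $K'$.
\end{proof}

\begin{lem}\label{L:descent}
Let $X'$ be a variety with a finite surjection to an irreducible component of $X_{\bar k}$. If the composite $|X'|\to|Y|$ is algebraic, then so is $\phi$.
\end{lem}
\begin{proof}
We may assume that $X$ is normal and that $X'$ is its normalization in a normal extension of $K$. Let $\sigma$ induce the composite. For any automorphism $\gamma$ of the extension, $\gamma\sigma$ induces the same map, so it differs from $\sigma$ by a power of Frobenius. This power is trivial because $\gamma$ has finite orbits. Thus $\sigma(K')\subset K^\perf$. For $V\subset Y$ open, $\sigma(\cO(V))$ is integral over the local rings of $\phi^{-1}(V)$, so the morphism descends to $X^\perf$.
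\end{proof}

\subsection{The pencil criterion}

Note that a constructible map takes closed points to closed points.

\begin{defn}\label{D:pencil}
A constructible map $\phi$ \emph{preserves the pencil} of a nonconstant $f\in K'$ if there are a dense open $U\subset X$ on which $\tilde f$ is defined, and a dominant morphism $\pi$ from $U$ to a $k$-curve, such that for all points $x\in U$
\[
\pi(x)\text{ is a closed point}\iff\tilde f(x)\text{ is a closed point}.
\]
It \emph{preserves pencils} if this holds for every nonconstant $f$.
\end{defn}

The rest of the section proves the following.

\begin{thm}\label{T:pencil}
If $Y$ is large and $\phi$ is constructible and preserves pencils, then $\phi$ is algebraic.
\end{thm}

\begin{pg}\label{P:setup}
By Lemma \ref{L:descent} we may assume that $k=\bar k$ and that $X$ is normal. Given $f$, replace the function field of the curve by its algebraic closure in $K$ and shrink $U$. We get a surjection $\pi_f:U_f\to B_f$ onto a smooth curve, with irreducible fibers, such that
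\[
\tilde f=\beta_f\circ\pi_f\quad\text{on }U_f(k)
\]
for some map $\beta_f$ from $B_f(k)$ to the closed points of $\A^1_{k'}$. The fibers of $\beta_f$ are finite, since level sets are proper closed subsets. Its image is cofinite, since $\phi$ is constructible.

If $f$ and $g$ are independent, then $(\pi_f,\pi_g)$ is dominant. Otherwise the image of $U_f\cap U_g$ under $(f,g)\circ\phi$ would have only finitely many closed points over each value of $f$, whereas it contains a dense open subset of the plane.
\end{pg}

\begin{lem}\label{L:extend}
Let $\sigma:K'\to K^\perf$ be a field embedding with $\sigma(k')\subset k$. Suppose that $\sigma f$ is nonconstant and algebraic over $k(B_f)$ for every nonconstant $f$. Then $\phi$ is algebraic and is induced by $\sigma$.
\end{lem}
\begin{proof}
We use the hypothesis in this form: $\tilde f$ is constant on almost all prime divisors on which $\sigma f$ is constant, and takes any given value on only finitely many of them.

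First we show that $k$ is algebraic over $\sigma(k')$. If not, choose independent $f_1,f_2\in K'$ and a general $\tau\in k$ transcendental over $\sigma(k')$. On a component $P$ of $\{\sigma f_1=\tau\}$ the map $\tilde f_1$ is constant, while $\sigma f_2$ is not. Let $Q\in k'[z]$ be the minimal polynomial of the value of $\tilde f_1$, and put $f=Q(f_1)f_2$. Then $\tilde f=0$ on a dense open subset of $P$, but $\sigma f$ is nonconstant on $P$. So this open subset meets infinitely many prime divisors on which $\sigma f$ is constant. On almost all of them $\tilde f$ is a nonzero constant, a contradiction.

Let $x\in X$ be closed and let $f\in\cO_{Y,\phi(x)}$. Then $\sigma f$ is not indeterminate at $x$ as a rational map to $\P^1$. Otherwise, by Zariski's main theorem, the closures of almost all its fibers would pass through $x$, and $\tilde f$ would take infinitely many values at $x$.

Suppose that $\sigma f$ has a pole along a prime divisor $P\ni x$. Choose independent $f_1,f_2\in\cO_{Y,\phi(x)}$ and an irreducible curve $\Gamma\ni x$ not contained in the poles of $\sigma f,\sigma f_1,\sigma f_2$. As $k$ is algebraic over $\sigma(k')$, there is a nonzero $q\in k'[f_1,f_2]$ such that $\sigma q$ vanishes on $\Gamma$. It then vanishes along a prime divisor $P'\supset\Gamma$, which is not a pole of $\sigma f$. For large $m$, the function $\sigma(qf^m)$ has a zero along $P'$ and a pole along $P$. It is therefore indeterminate at $x$, which we have excluded.

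Hence $\sigma(\cO_{Y,\phi(x)})\subset\cO_{X,x}^\perf$. This map is local because $k$ is algebraic over $\sigma(k')$. For each affine open $V\subset Y$ we obtain a morphism $\phi^{-1}(V)^\perf\to V$ that agrees with $\phi$ on closed points, hence everywhere. These morphisms glue.
\end{proof}

\subsection{The case of infinite fields}

Assume that $k'$ is infinite. We construct $\sigma$ from the level sets over $k'$-rational points. Below, $f$ and $g$ denote nonconstant elements of $K'$.

\begin{claim}\label{C:quotient}
There are a smooth projective curve $C_f$, a dominant map $\rho_f:U_f\to C_f$ factoring through $\pi_f$, and an injection $\iota_f$ from a cofinite subset of $k'$ to $C_f(k)$, such that for almost all $\alpha\in k'$ and all $x\in U_f(k)$
\begin{equation}\label{E:fibers}
\rho_f(x)=\iota_f(\alpha)\iff\tilde f(x)=\alpha.
\end{equation}
\end{claim}
\begin{proof}
Choose $g$ independent of $f$ and put $U=U_f\cap U_g$. There is an $N$ such that, for almost all $b\in B_f(k)$, at most $N$ points of $\{b\}\times B_g$ lie outside $(\pi_f,\pi_g)(U)$. Fix $I\subset k'$ with $2N+1$ elements. Let $R$ be the set of pairs $(\pi_f(x),\pi_f(x'))$, where $x,x'\in U(k)$ satisfy
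\[
\pi_g(x)=\pi_g(x'),\qquad (f-g)(\phi(x))=(f-g)(\phi(x'))\in I.
\]
It is constructible because $\phi$ is continuous. Translation by an element of $k'$ permutes the closed points of $\A^1_{k'}$, so $(b,b')\in R$ implies $\beta_f(b)=\beta_f(b')$. In particular the fibers $R(b)$ are finite.

Conversely, for almost all $\alpha\in k'$ any two points $b,b'\in\beta_f^{-1}(\alpha)$ are related by $R$. Indeed, the sets $\beta_g^{-1}(\alpha-c)$ with $c\in I$ are disjoint and nonempty. So one of them contains a point $b''$ for which both $(b,b'')$ and $(b',b'')$ are in the image of $U$.

Thus $R$ contains infinitely many points of the diagonal. For almost all $b$, the set $R(b)$ therefore contains $b$ and has a fixed cardinality $d$. The map $b\mapsto R(b)\in\operatorname{Sym}^dB_f$ has constructible graph. After composing with a power of Frobenius, it agrees almost everywhere with a morphism. Let $C_f$ be the smooth projective model of the image. Then $\beta_f^{-1}(\alpha)$ is a fiber of $B_f\to C_f$ for almost all $\alpha$.
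\end{proof}

\begin{claim}\label{C:translate}
Let $f,g$ be independent and put $h=f-g$. For almost all $c\in k'$ there is an isomorphism $\theta_c:C_f^\perf\to C_g^\perf$ such that
\begin{enumerate}
\item[(i)] $\theta_c(\iota_f(\alpha))=\iota_g(\alpha-c)$ for almost all $\alpha$, and
\item[(ii)] $\rho_g=\theta_c\circ\rho_f$ on the level set $\tilde h=c$ in $U_f\cap U_g\cap U_h$.
\end{enumerate}
\end{claim}
\begin{proof}
For almost all $c$, this level set is a nonempty union of fibers $P$ of $\pi_h$, on each of which $\rho_f$ and $\rho_g$ are nonconstant. By \eqref{E:fibers}, for almost all $\alpha$ the conditions $\rho_f=\iota_f(\alpha)$ and $\rho_g=\iota_g(\alpha-c)$ are equivalent on $P$. So both projections of the curve $\overline{(\rho_f,\rho_g)(P)}$ have infinitely many one-point fibers, and they are purely inseparable. This curve is the graph of $\theta_c$. By (i) it does not depend on $P$.
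\end{proof}

\begin{pg}
For suitable $c,c'$, the isomorphism $\theta_c\theta_{c+c'}^{-1}\theta_{c'}$ carries $\iota_f$ to $\iota_g$ almost everywhere, and it is the only one that does so. Any two nonconstant functions are both independent of a third. We may therefore identify all the pairs $(C_f^\perf,\iota_f)$ with a single pair $(C^\perf,\iota)$.

For $\gamma\in\PGL_2(k')$, the data $(C_f,\rho_f,\iota_f\circ\gamma^{-1})$ satisfy \eqref{E:fibers} for the function $\gamma(f)$. Hence there is a unique automorphism $\gamma_*$ of $C^\perf$ with $\gamma_*\circ\iota=\iota\circ\gamma$ almost everywhere. This defines a faithful action of $\PGL_2(k')$. In characteristic $p$, the automorphism $\gamma_*$ sends $k(C)$ to $k(C)^{p^{n(\gamma)}}$ for a homomorphism $n:\PGL_2(k')\to\Z$. The abelianization of $\PGL_2(k')$ is torsion, so $n=0$. Thus the group acts on $C$ itself. It has no abelian subgroup of finite index, so $C\cong\P^1$.

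The translations by $k'$ now form an infinite abelian subgroup of $\PGL_2(k)$. The identity component of its Zariski closure is not a torus, since the scalings by $k'^\times$ normalize it and would have to act on it by $\pm1$. So it is unipotent. In a suitable coordinate $z$ on $C$, translation by $c$ acts as $z\mapsto z+j(c)$ with $j$ additive and $j(1)=1$. Scaling by $a$ acts by an affine map, whose multiplier $m(a)$ satisfies $m(a)j(c)=j(ac)$. Taking $c=1$ gives $m=j$, so $j:k'\to k$ is a field embedding. Put
\[
\sigma_f=z\circ\rho_f\in k(B_f)^\perf.
\]
\end{pg}

\begin{claim}\label{C:generic}
After adding a constant to $z$, we have $\iota=j$ almost everywhere. For independent $f,g$ we then have $\sigma_{f-g}=\sigma_f-\sigma_g$ and $\sigma_{fg}=\sigma_f\sigma_g$.
\end{claim}
\begin{proof}
Put $h=f-g$. By Claim \ref{C:translate}, for almost all $c$ the function $\sigma_f-\sigma_g$ equals $j(c)$ on the whole fiber $\sigma_h=\iota(c)$ in a fixed dense open set. Hence $\sigma_f-\sigma_g=r(\sigma_h)$ for some $r\in k(z)^\perf$, which is determined by the equation $r\circ\iota=j$. The function $r(z)-z$ is invariant under translation by each $j(c)$, as we see by evaluating on the image of $\iota$. So it is constant, and we shift $z$ to make it zero. This proves the first two assertions.

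The map $(\sigma_f,\sigma_g)$ is dominant. So the points where it takes a value $(j(\alpha),j(\alpha'))$, with $\alpha,\alpha',\alpha\alpha'$ outside a given finite set, are dense. At such points of $U_f\cap U_g\cap U_{fg}$, \eqref{E:fibers} gives $\sigma_{fg}=j(\alpha\alpha')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pencil} for infinite $k'$]
For $a\in K'$ put $\sigma(a)=\sigma_{a+f}-\sigma_f$, where $f$ is transcendental over $k'(a)$. If $a$ is nonconstant, this is $\sigma_a$. If $a$ is constant, it does not depend on $f$, because $\sigma_{a+f}-\sigma_{a+g}=\sigma_f-\sigma_g$ for independent $f,g$. On $k'$ it is $j$.

The $k'$-vector space $K'$ is not a finite union of proper affine subspaces. So given $a$ and $b$, we can choose $f$ such that $f$ computes $\sigma(b)$ and $\sigma(a+b)$, and $b+f$ computes $\sigma(a)$. This shows that $\sigma$ is additive. The identity $\sigma(ab)=\sigma(a)\sigma(b)$ holds for independent $a,b$ by Claim \ref{C:generic}. It extends by additivity: if $a$ is nonconstant then every $b$ is a difference of two elements independent of $a$, and every constant is a difference of two nonconstant elements. Now apply Lemma \ref{L:extend}.
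\end{proof}

\subsection{The case of finite fields}

\begin{proof}[Proof of Theorem \ref{T:pencil} for finite $k'$]
Here $\dim Y\geq3$. Fix a nonconstant $t\in K'$, and let $Y_\eta$ and $X_\eta$ be the generic fibers of $t$ and $\pi_t$. Then $Y_\eta$ is large over $k'(t)$, and $X_\eta=U_t\cap\phi^{-1}(Y_\eta)$. So $\phi$ restricts to a dominant constructible map $X_\eta\to Y_\eta$.

This map preserves pencils. Let $f$ be independent of $t$, and let $S$ be the closure in $U_t\cap U_f$ of a point $x\in X_\eta\cap U_f$. The set $(\pi_t,\pi_f)(S)$ has dimension $1$ exactly when $\pi_f$ is constant on every subvariety of $S$ on which $\pi_t$ is constant. Since $\phi$ is constructible, $(t,f)(\phi(S))$ has dimension $1$ exactly when the same holds for $\tilde f$ and $\tilde t$. These two conditions agree by Definition \ref{D:pencil}.

By the case already proved, $X_\eta\to Y_\eta$ is induced by some $\sigma:K'\to K^\perf$. By Lemma \ref{L:easy}, $k(B_t)$ and $\sigma(k'(t))$ have the same algebraic closure. So $k$ is locally finite, and $\sigma$ takes nonconstant functions to nonconstant functions. If a nonconstant $f$ is algebraic over $k'(t)$, then $\sigma f$ is algebraic over $k(B_t)=k(B_f)$. If $f$ is independent of $t$, then almost every prime divisor on which $\sigma f$ is constant meets $X_\eta$, so $\tilde f$ is constant on it. Again $\sigma f$ is algebraic over $k(B_f)$. Lemma \ref{L:extend} applies.
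\end{proof}

\section{Units on hypersurface sections}\label{S:units}

In this section we find hypersurfaces whose units come from the ambient variety. We use them to test topologically whether a divisor has an equation that is constant on another divisor.

\subsection{The generic section}

Let $\kappa$ be algebraically closed. For a $\kappa$-variety $U$ put $\Lambda(U)=\cO(U)^\times/\kappa^\times$. This finitely generated free group is unchanged by extension to a larger algebraically closed field.

Fix a smooth $\kappa$-variety $U$ of dimension $n\geq2$ and a finite-dimensional subspace $V\subset\cO(U)$. Let $M$ be the projective space of lines in $V$, and let $\cT\subset U\times M$ be the universal zero scheme. The next proof is that of \cite{PS}, with the fourth moment in place of the variance.

\begin{lem}\label{L:count}
Suppose that the elements of $V$ take arbitrary values at any four points. Let $\Theta$ be a variety of dimension $\dim M-1$, finite over $M$. Then $\cT\times_M\Theta$ has dimension $\dim\Theta+n-1$, and has only one irreducible component of that dimension.
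\end{lem}
\begin{proof}
By spreading out and specializing, we may assume that the data are defined over a finite field. Let $\F_q$ run through its finite extensions and put $N=\dim M$. For a random $h\in V(\F_q)$, the events $h(x)=0$ with $x\in U(\F_q)$ have probability $1/q$, and any four of them are independent. So the number $\nu(h)$ of rational zeros has mean $\mu=\#U(\F_q)/q\sim q^{n-1}$, and its fourth central moment is at most $\mu+3\mu^2$. The fibers of $\Theta\to M$ are bounded, so H\"older's inequality gives
\[
\sum_{\theta\in\Theta(\F_q)}|\nu(\theta)-\mu|
=O\bigl(q^{3(N-1)/4}(q^N\mu^2)^{1/4}\bigr)=O\bigl(q^{-1/4}\cdot q^{N-1}\mu\bigr).
\]
Thus $\cT\times_M\Theta$ has $(1+o(1))q^{N+n-2}$ rational points. The Lang--Weil estimate \cite{LW} finishes the proof.
\end{proof}

\begin{prop}\label{P:generic}
Suppose that $V$ surjects onto the functions on every subscheme of $U$ of length at most $5$. Then the geometric generic fiber $T$ of $\cT\to M$ is smooth and irreducible, and $\Lambda(U)\to\Lambda(T)$ has finite cokernel.
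\end{prop}
\begin{proof}
The first assertion is Bertini's theorem. The generic member through a generic point of $U$ is a base change of the generic member. So after extending $\kappa$, we may replace $V$ by the subspace of functions vanishing at a point $x_0\in U(\kappa)$. Then Lemma \ref{L:count} applies on $U\setminus\{x_0\}$, and the part $\cT^\circ$ of $\cT$ over this set is a projective bundle. Let $\cT^{\rm sm}$ be the smooth locus of $\cT\to M$. Since $V$ separates tangent vectors, its complement has codimension at least $2$ both in $\cT^\circ$ and in the section $\{x_0\}\times M$.

Let $w$ be a unit on $T$, scaled so that $w(x_0)=1$. It is defined over a finite extension of $\kappa(M)$. Let $M'$ be the normalization of $M$ in that extension. We claim that $w$ is a unit on the normal variety $\cT^{\rm sm}\times_MM'$. Any zero or pole dominates a prime divisor $\Theta\subset M'$. Over the discrete valuation ring $\cO_{M',\Theta}$ our family is smooth, has irreducible special fiber by Lemma \ref{L:count}, and has the section $x_0$. So $w$ is a unit times a power of a uniformizer. Evaluating at $x_0$ shows that the exponent is zero, as claimed.

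Thus $w$ is a unit on the normalization of $\cT^\circ$ in the function field of $\cT^{\rm sm}\times_MM'$. This normalization is proper over $U\setminus\{x_0\}$, so $w^{\pm1}$ are integral over the local rings of $U\setminus\{x_0\}$. Replacing $w$ by a power, we may assume that it is separable over $\kappa(U)$. It then generates the function field of a finite \'etale cover of an open subset of $U$. The pullback of this cover to $T$ is irreducible by Bertini's theorem, and $w$ gives it a rational section. So the cover is trivial and $w\in\cO(U)^\times$.
\end{proof}

\subsection{Specialization}

\begin{lem}\label{L:special}
Let $U$ be smooth and geometrically integral of dimension at least $2$ over an infinite finitely generated field $L$. Let $h_0,\dots,h_N\in\cO(U)$ span over $\bar L$ a space as in Proposition \ref{P:generic}. Then for all $r$ in a separable Hilbert subset of $L^N$, the zero scheme $T_r$ of $h_0+\sum r_ih_i$ is smooth and geometrically integral, and $\Lambda(U_{\bar L})\to\Lambda(T_{r,\bar L})$ has finite cokernel.
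\end{lem}
\begin{proof}
Fix a prime $\ell$ invertible in $L$. Let $T$ be any smooth geometrically integral variety over a finitely generated extension $L_1$ of $L$, and put $\bar T=T_{\bar L_1}$. We claim that $\Lambda(\bar T)\otimes\Q_\ell$ is the space of vectors with finite Galois orbit in $H^1(\bar T,\Q_\ell(1))$. Kummer theory embeds it in this space. Conversely, after a finite extension we may assume that a given vector is invariant and that $T$ has a rational point. For $m$ a power of $\ell$, the Hochschild--Serre sequence then identifies the invariants of $H^1(\bar T,\mu_m)$ with $H^1(T,\mu_m)/H^1(L_1,\mu_m)$. This is an extension of $\Pic(T)[m]$ by $(\cO(T)^\times/L_1^\times)/m$. The group $\Pic(T)$ is finitely generated \cite{Ka}, so it contributes nothing in the limit over $m$. The claim follows.

Apply Deligne's generic base change theorem \cite{D} to $\mu_\ell$ and use d\'evissage. Over a dense open subset of $\A^N_L$, the fibers are smooth and geometrically integral, and their groups $H^1(\bar T_r,\Q_\ell(1))$ form a lisse sheaf. Its monodromy group is a compact $\ell$-adic Lie group, so has open Frattini subgroup. As in \cite[\S10.6]{S}, there is therefore a Hilbert set of points $r$ at which the Galois group of $L$ maps onto the whole monodromy group. For such $r$, the fiber at $r$ and the generic fiber have the same vectors with finite orbit. By the claim and Proposition \ref{P:generic}, these are spanned by the image of $\Lambda(U_{\bar L})$.
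\end{proof}

\begin{pg}\label{P:order}
For the rest of this section, $X$ is a large, smooth, geometrically integral affine variety over a perfect field $k$, and $U\subset X$ is a dense open subset.

We will often use the following remark. Let $T$ be a subvariety, let $P\not\supset T$ be a prime divisor, and let $x\in T\cap P$. Suppose that the divisor of a rational function $u$ equals $cP$ near $x$. Then $u|_T$ is a unit at $x$ if and only if $c=0$, and it vanishes at $x$ if and only if $c>0$. This is clear on writing $u$ as a unit times a power of a local equation of $P$.
\end{pg}

\begin{prop}\label{P:section}
Let $\Gamma$ and $W$ be disjoint proper closed subsets of $X$, with $\Gamma$ of codimension at least $2$. There is a prime divisor $T\subset X$ that contains $\Gamma$, misses $W$ and meets $U$, such that
\begin{enumerate}
\item[(i)] every unit on $T\cap U$ has a power that extends to a unit on $U\setminus W$, and
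\item[(ii)] the kernel of $\Pic(U)\to\Pic(T\cap U)$ has finite rank.
\end{enumerate}
\end{prop}
\begin{proof}
If $k$ is not locally finite, put $L=k$ and $U^\circ=U\setminus W$. If $k$ is locally finite, choose $t\in\cO(X)$ with $dt\neq0$. In that case let $L$ be the algebraic closure of $k(t)$ in $K$, and let $U^\circ$ be the smooth locus of the generic fiber of $t$ on $U\setminus W$. In both cases $U^\circ$ is smooth and geometrically integral of dimension at least $2$ over $L$.

Let $\Sigma$ be the set of prime divisors of $X$ that miss $U^\circ$ and do not lie in $W$. We enlarge $\Gamma$ and then $W$ by closed sets of codimension at least $2$, keeping them disjoint, so that every $P\in\Sigma$
\begin{itemize}
\item has a point in $\Gamma$ that lies on no other member of $\Sigma$, and lies in $U$ if $P$ meets $U$;
\item meets $W$.
\end{itemize}
Any finite number of divisors $P$ can be handled by adding closed points. If $k$ is locally finite, almost all of them are handled by adding one curve whose generic point lies in $U^\circ$. Such a curve can be chosen to miss any given proper closed set. To see this, take a general closed point and cut out the curve by local coordinates complementary to $t$, one of which equals $1$ on the given set.

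Remove $\Gamma\cup W$ from $U^\circ$, which does not change its units. Let $h_0\in\cO(X)$ be $0$ on $\Gamma$ and $1$ on $W$. Let $h_1,\dots,h_N$ be the products of generators of the ideal of $\Gamma\cup W$ with the monomials of degree at most $4$ in affine coordinates on $X$. These data descend to an infinite finitely generated subfield $L_0\subset L$, where Lemma \ref{L:special} applies. By Hilbert's irreducibility theorem \cite[\S\S12.2, 13.4]{FJ}, the resulting Hilbert set contains a point $r$. In the locally finite case we may take $L_0$ finite and separable over $\F_p(t)$, and $r\in\F_p[t]^N$. Then $h=h_0+\sum r_ih_i$ lies in $\cO(X)$.

The divisor $T=V(h)$ contains $\Gamma$ and misses $W$. So it contains no member of $\Sigma$, and is prime. By Lemma \ref{L:special} and a norm down to $L$, a power of any unit on $T\cap U$ extends to a unit $u$ on $U^\circ$. By \ref{P:order}, $u$ has order zero along every member of $\Sigma$ that meets $U$. This proves (i).

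For (ii) we may pass to $\bar k$. Recall that if $A$ is the Albanese variety of a smooth variety, then the map from $A^\vee(\bar k)$ to its Picard group has finitely generated kernel and cokernel. This follows from the theory of the Picard variety \cite{L} and the N\'eron--Severi theorem. If $k$ is locally finite, $\Pic(U)$ itself therefore has finite rank. Otherwise, we may take $r$ general enough that $T\cap U^\circ$ generates the Albanese variety of $U^\circ$ \cite[VIII, \S2]{L}. The dual map of Picard varieties then has finite kernel, and (ii) follows.
\end{proof}

\subsection{A topological test for equations}

Call a subset of a variety $Z^\circ$ \emph{rigid} for $Z^\circ$ if every unit on $Z^\circ$ that equals $1$ on the subset is a root of unity.

\begin{lem}\label{L:rigid}
Let $Z$ be an affine $k$-variety of dimension at least $1$, and at least $2$ if $k$ is locally finite. Every dense open $Z^\circ\subset Z$ contains a nonempty proper closed subset of $Z$ that is rigid for $Z^\circ$.
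\end{lem}
\begin{proof}
For each nonempty proper closed $\Gamma\subset Z$ inside $Z^\circ$, the units on $Z^\circ$ that are torsion on $\Gamma$ form a group of finite rank. Choose $\Gamma$ to minimize this rank. Suppose that the group contains a non-torsion unit $u$, which must be nonconstant. If $k$ is not locally finite, add to $\Gamma$ a closed point where $u$ is not a root of unity. If $k$ is locally finite, choose $a\in\cO(Z)$ independent of $u$ and vanishing on $Z\setminus Z^\circ$, and add to $\Gamma$ a general fiber of $a$. In both cases the rank drops, a contradiction.
\end{proof}

The order of the choices in the next statement matters. In Section \ref{S:tame}, the divisor $W$ will depend on $T$ through the unknown map $\phi$.

\begin{prop}\label{P:test}
Let $D$ and $Z$ be disjoint nonempty divisors in $U$. There is a prime divisor $T\subset X$, meeting $D$ and $Z$, with the following property.

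Let $W\supset T\cap U$ and $Z^+\supset Z$ be divisors in $U$ with no common component. Assume that $Z^+$ misses $D$, and that each component of $W$ meets $Z^+$ at a point on no other component of $W$. Then there is a prime divisor $T'\subset X$, meeting $Z$ and missing the closure of $W$, for which the following holds. If some divisor $E$ in $U$ satisfies
\begin{equation}\label{E:test}
E\cap(T\cup Z^+)=\emptyset,\qquad E\cap T'=D\cap T',
\end{equation}
then there is $u\in\cO(U)$ with $V(u)=D$ and $u|_Z=1$.
\end{prop}
\begin{proof}
Choose $T$ by applying Proposition \ref{P:section} to $U\setminus D$. We require it to contain a rigid subset for each component of $Z$, and a point of each component of $D$ lying on no other. Choose a divisor $G\subset U$ such that the kernel of $\Pic(U\setminus D)\to\Pic(T\cap U\setminus D)$ becomes torsion on $U\setminus(D\cup G)$.

Given $W$ and $Z^+$, choose $T'$ by applying Proposition \ref{P:section} to $U\setminus(D\cup G)$ and the closure of $W$. We require it to contain a rigid subset for $Z_j\setminus W$ for each component $Z_j$ of $Z^+$. We also require it to contain, for each component of $D\cup G$ not in $W$, a point on no other component of $D\cup G\cup W$. Note that no component of $D$ lies in $W$.

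Let $E$ satisfy \eqref{E:test}. It has no component in $D\cup G\cup W$. As $E$ misses $T$, there is a rational function $v$ whose divisor on $U$ is $mE$, with $m>0$, plus a combination of components of $D\cup G$. Its restriction to $T'\cap U\setminus(D\cup G)$ is a unit. After taking a power and dividing by a unit on $U\set(D\cup G\cup W)$, we may assume that
\[
v|_{T'}=1,\qquad \operatorname{div}(v)-mE\text{ is supported on }D\cup G\cup W.
\]
Apply \ref{P:order} at the chosen points of $T'$. It shows that $v$ has order zero along each component of $G$ not in $D\cup W$. Moreover, $v$ has a pole along each component of $D$; otherwise it would vanish at the chosen point, which lies on $E$.

Now $v$ is a unit on each $Z_j\setminus W$ and equals $1$ on a rigid subset. After taking a power, $v|_{Z^+}=1$. Applying \ref{P:order} on $Z^+$, we see that $v$ has order zero along every component of $W$.

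Hence $v^{-1}$ is a unit on $T\cap U\setminus D$. Let $u$ be a unit on $U\setminus D$ extending a positive power of it. By \ref{P:order} on $T$, the function $u$ vanishes along every component of $D$. So $u\in\cO(U)$ and $V(u)=D$. Finally $u=1$ on $T\cap Z$, so a power of $u$ equals $1$ on $Z$.
\end{proof}

\section{The theorem for tame maps}\label{S:tame}

In this section we prove statement {\bf A}. We assume that $k=\bar k$ and that $\phi$ is continuous, dominant and constructible.

\subsection{Algebraic geometry lemmas}

The first lemma is a variant of a result in \cite[\S5.2]{KLOS1}.

\begin{lem}\label{L:bounded}
Let $D_1,D_2,\dots$ be pairwise disjoint prime divisors of bounded degree in a smooth variety $X_1\subset\A^m_k$. Then some nonconstant rational function is constant on infinitely many of them.
\end{lem}
\begin{proof}
Their projective closures lie in a finite type part of the Hilbert scheme. After passing to a subsequence, they form a dense subset of a variety $H$ that parametrizes distinct prime divisors $D_s$. The set of pairs $(s,s')$ with $D_s\cap D_{s'}=\emptyset$ is constructible and dense, so it contains a dense open subset of $H\times H$. Hence there is an irreducible affine curve $H'$, locally closed in $H$, such that infinitely many of the $D_i$ meet only finitely many $D_s$ with $s\in H'$.

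The total space of the family over $H'$ is finite over a dense open subset of $X_1$. Take a nonconstant regular function $\tau$ on $H'$, and a nonconstant coefficient $\pi$ of its minimal polynomial over $k(X_1)$. On that open set, $\pi(x)$ is an elementary symmetric function of values $\tau(s)$ with $x\in D_s$. So on each of infinitely many $D_i$ it takes finitely many values, and is constant.
\end{proof}

\begin{lem}\label{L:onepencil}
Let $f\in K'$ be nonconstant. Suppose that there are infinitely many prime divisors on which both $\tilde f$ and a fixed nonconstant $\pi\in K$ are constant. Suppose also that either
\begin{enumerate}
\item[(i)] on some dense open set, all level sets of $\tilde f$ are divisors, or
\item[(ii)] $k'$ is uncountable.
\end{enumerate}
Then $\phi$ preserves the pencil of $f$.
\end{lem}
\begin{proof}
As in \ref{P:setup}, replace $\pi$ by a map from a dense open set onto a curve, with irreducible fibers. Then $\tilde f$ is constant on infinitely many fibers, with infinitely many values. A subvariety dominating the curve meets almost all fibers, so $\tilde f$ is not constant on it. Hence each level set lies in finitely many fibers.

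In case (i), each level set is then a union of fibers. In case (ii), suppose that $\tilde f$ is nonconstant on infinitely many fibers. Each of these has cofinite image in $\A^1_{k'}$, so countably infinitely many of them take a common value, which is impossible. Thus in both cases $\tilde f$ is constant on almost all fibers, and we remove the others.
\end{proof}

\subsection{The generically finite case}

\begin{prop}\label{P:finite}
If $Y$ is large, $\dim X=\dim Y$, and $\phi$ is closed over a dense open subset of $Y$, then $\phi$ preserves pencils.
\end{prop}

\begin{pg}
Passing to the perfect closure of $k'$ changes neither $|Y|$ nor the assertion. After shrinking $Y$ and enlarging $k'$ to the field of constants, we may assume that $Y$ is smooth, affine and geometrically integral over a perfect field, and that $\phi$ is closed. Put $n=\dim Y$.

Let $X_1\subset X$ be a smooth dense affine open subset and let $f\in K'$ be nonconstant. Since $\phi(X\setminus X_1)$ has dimension less than $n$, there is a dense affine open $U\subset Y$ with $f\in\cO(U)$ and
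\[
\widetilde U:=\phi^{-1}(U)\subset X_1.
\]
Replacing $f$ by a polynomial in $f$, we may assume that it has a zero in $U$. We will apply Proposition \ref{P:test} first on $Y$ and then on $X_1$.
\end{pg}

\begin{lem}\label{L:down}
If $C\subset U$ is a prime divisor, then every irreducible component of $\phi^{-1}(C)$ maps onto $C$. Consequently, images and preimages of divisors under $\widetilde U\to U$ are divisors.
\end{lem}
\begin{proof}
Let $\widetilde C$ be the union of the components that map onto $C$, and let $R$ be the union of the others. Suppose that there is a closed point $x\in R\setminus\widetilde C$.

We first find $a\in\cO(X_1)$ that equals $1$ on $\widetilde C$ and vanishes on an uncontracted prime divisor through $x$. Let $S\ni x$ be an uncontracted subvariety of $X_1$ missing the closure of $\widetilde C$, of maximal dimension. If $\dim S\leq n-2$, choose a function that is $0$ on $S$, is $1$ on $\widetilde C$, and vanishes on no prime divisor in $\phi^{-1}(\overline{\phi(S)})$. Applying Lemma \ref{L:enlarge} to a component of its zero set contradicts maximality. So $S$ is a divisor, and $a$ exists.

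Let $D\subset U$ be the union of the images of the uncontracted components of $V(a)\cap\widetilde U$. Remove from $U$ the set $\phi(R)$ and the images of the other components, and call the result $U'$. Its complement in $U$ has codimension at least $2$, and $D$ and $C$ are disjoint in $U'$. Apply Proposition \ref{P:test} to $U'\subset Y$, with $Z=Z^+=C\cap U'$ and $W=T\cap U'$. This gives disjoint prime divisors $T,T'\subset Y$.

Choose $b\in\cO(X_1)$ equal to $0$ on $\phi^{-1}(T)$ and $1$ on $\phi^{-1}(T')$, and put
\[
e=1+(a-1)b.
\]
The closed subset $\phi(V(e))\cap U'$ of $U'$ satisfies \eqref{E:test}. So does the union $E$ of its components of codimension $1$. To see this, let $\Theta$ be a component of $D\cap T'\cap U'$, which has dimension $n-2$. Some component $H$ of $V(e)\cap\phi^{-1}(U')$ has $\phi(H)\supset\Theta$. If equality held, then $H$ would lie in $\phi^{-1}(T')$ and so be a contracted component of $V(a)$. We have removed these, so $\phi(H)$ is a divisor.

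We obtain $u\in\cO(U')=\cO(U)$ that vanishes on $D$ and equals $1$ on $C$. This is absurd, as $\phi(x)\in D\cap C$.
\end{proof}

\begin{lem}\label{L:large}
The variety $X$ is large.
\end{lem}
\begin{proof}
Otherwise $n=2$ and $k$ is locally finite. Let $D\subset U$ be a prime divisor. Let $Z\subset U$ be a divisor that misses $D$ and contains a rigid subset for $U\setminus D$. Then no $u\in\cO(U)$ has $V(u)=D$ and $u|_Z=1$. Take $T,T'\subset Y$ from Proposition \ref{P:test}, with $Z^+=Z$ and $W=T\cap U$.

Let $N$ be the closure in $X_1$ of $\phi^{-1}(T\cup T'\cup Z)\cap\widetilde U$. The Picard group of an affine curve over a locally finite field is torsion. So the finite set $\phi^{-1}(D\cap T')$ is the zero set of a function on $N$, which we lift to $e\in\cO(X_1)$. Then $\phi(V(e)\cap\widetilde U)$ is a divisor satisfying \eqref{E:test}, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:finite}]
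By Lemma \ref{L:down}, the sets
\[
D=\phi^{-1}(V(f)),\qquad Z_m=\phi^{-1}(V(f^m-1))
\]
are divisors in $\widetilde U$. Fix $m$ with $Z_m\neq\emptyset$. By Lemma \ref{L:large} we can apply Proposition \ref{P:test} to $D$ and $Z_m$ in $\widetilde U\subset X_1$, obtaining $T$. Put $C=\phi(T\cap\widetilde U)$ and $W=\phi^{-1}(C)$.

Since $T$ meets $D$ and $Z_m$, the function $f$ is nonconstant on $C$. So it takes roots of unity as values on a dense subset of $C$. Every component of $W$ maps onto $C$. Hence $W$ and $Z^+=Z_{m'}$ satisfy the hypotheses of Proposition \ref{P:test} for a suitable multiple $m'$ of $m$, and we obtain $T'$.

The set $\phi(T'\cap\widetilde U)$ is closed in $U$ and misses $C$. Choose $b\in\cO(U)$ equal to $1$ on it and $0$ on $C$. Then
\[
E=\phi^{-1}\bigl(V(1+(f^{m'}-1)b)\bigr)
\]
is a divisor by Lemma \ref{L:down}, and it satisfies \eqref{E:test}. So there is a nonconstant unit on $\widetilde U\setminus D$ that equals $1$ on $Z_m$.

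The units on $\widetilde U\setminus D$ that are torsion on $Z_m$ thus form a saturated subgroup of finite positive rank. These subgroups decrease as $m$ becomes more divisible, so they stabilize. Hence a single non-torsion unit $\pi$ is torsion on every $Z_m$. It is nonconstant, and Lemma \ref{L:onepencil}(i) applies by Lemma \ref{L:down}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of statement {\bf A}]
Necessity and uniqueness are Lemmas \ref{L:easy} and \ref{L:unique}. Let $\phi$ be tame. Its composite with the projection from a component of $X_{\bar k}$ is tame, so by Lemma \ref{L:descent} we may indeed assume $k=\bar k$. By Theorem \ref{T:pencil}, it suffices to show that $\phi$ preserves the pencil of each nonconstant $f$. Let $X_1\subset\A^m_k$ be a smooth dense affine open subset of $X$ on which $\tilde f$ is defined.

Let $S\subset X_1$ be an uncontracted surface. By Lemma \ref{L:enlarge}, it lies in an uncontracted subvariety of $X$ of dimension $\dim Y$. The restriction of $\phi$ to that subvariety is algebraic by Proposition \ref{P:finite} and Theorem \ref{T:pencil}. By Lemma \ref{L:descent}, so is $S\to\overline{\phi(S)}$. Thus $f$ pulls back to a regular function $f_S$ on the perfection of the normalization of $S$. There each level set of $\tilde f$ is a finite union of fibers of $f_S$, and the level sets over $0$ and $1$ are the fibers over $0$ and $1$.

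\emph{The level sets in $X_1$ are divisors.} Suppose that a level set $G$ has codimension at least $2$ at a closed point $x\in G$. Take an irreducible curve through $x$ on which $\tilde f$ is nonconstant. Cutting by general hypersurfaces containing this curve, we get an uncontracted surface $S$ such that $x$ is isolated in $S\cap G$. This is impossible, as the fibers of $f_S$ have no isolated points.

\emph{Their components have bounded degree.} Let $G_0$ and $G_1$ be the level sets over $0$ and $1$, and let $P$ be a component of any level set. Choose a general flag $C\subset S\subset X_1$ of linear sections of dimensions $1$ and $2$. Both are smooth and irreducible, $S\cap P$ is irreducible, and $C\cap P$ has $\deg P$ points. The curve $C$ meets two different level sets, so it is uncontracted, and hence so is the general surface section $S$ containing it.

Let $\bar C$ be the smooth projective model of $C$. Twisting $f_S|_C$ by a power of Frobenius if necessary, we get a separable map $w:\bar C\to\P^1$. It is constant on $C\cap P$, because $f_S$ is constant on $S\cap P$. The Riemann--Hurwitz formula gives
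\begin{align*}
\deg P\leq\deg w&\leq 2g(\bar C)-2+\#w^{-1}\{0,1,\infty\}\\
&\leq 2g(\bar C)-2+\deg G_0+\deg G_1+\deg X_1.
\end{align*}
The genus is bounded in terms of $\deg X_1$, so this bound is independent of $P$.

Lemmas \ref{L:bounded} and \ref{L:onepencil}(i) now show that $\phi$ preserves the pencil of $f$.
\end{proof}

\begin{proof}[Proof of the Corollary]
In (i), every morphism takes closed points to closed points, since these are the points with residue field algebraic over $\Q$. The factorization in the proof of Lemma \ref{L:easy} shows that a surjective morphism is closed. Now apply statement {\bf A}.

In (ii), the homeomorphism is algebraic, so $X$ is large by Lemma \ref{L:easy}, and the inverse is algebraic too. By Lemma \ref{L:unique}, both composites of the resulting morphisms of perfections are the identity or a power of Frobenius.
\end{proof}

\section{Results over uncountable fields}

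\subsection{Constructible maps}

\begin{proof}[Proof of statement {\bf B}]
Necessity is Lemma \ref{L:easy}. Let $\phi$ be constructible. As before we may assume $k=\bar k$. Fix a nonconstant $f\in K'$ and a smooth dense affine open $X_1$ on which $\tilde f$ is defined. Countably many proper closed subsets cannot cover $X_1(k)$. So there are uncountably many nonempty level sets, and $k'$ is uncountable.

Suppose that there is an infinite sequence of closed points of $\A^1_{k'}$ whose level sets contain no prime divisor. Choose two points of $X_1(k)$ outside these level sets, with different values of $\tilde f$. A very general complete intersection curve through the two points is irreducible and misses all of these level sets. But its image under $\tilde f$ is constructible and infinite, hence cofinite, a contradiction.

So almost all level sets contain a prime divisor. Infinitely many of these divisors have the same degree. By Lemmas \ref{L:bounded} and \ref{L:onepencil}(ii), $\phi$ preserves the pencil of $f$. Theorem \ref{T:pencil} completes the proof.
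\end{proof}

\subsection{Counterexamples with weaker hypotheses}\label{SS:examples}

\begin{example}
The Main Theorem fails if $Y$ is not large, even for homeomorphisms. Every permutation of the closed points of a curve is a homeomorphism. By \cite{WK}, the projective planes over $\overline\F_p$ and $\overline\F_q$ are homeomorphic for all primes $p$ and $q$.
\end{example}

\begin{example}
Continuity alone is not enough, even over $\mathbf C$. Choose injections $\alpha,\beta:\mathbf C\to\mathbf C$ with disjoint images whose union is algebraically independent over $\Q$, and put $\phi(x,y)=(\alpha(x),\beta(y))$. Let $P$ be a nonzero polynomial. Outside a finite subset, the union stays algebraically independent over the field generated by the coefficients of $P$. So $\phi^{-1}(V(P))$ is a finite union of points and of horizontal and vertical lines. Thus $\phi$ defines a continuous dominant self-map of $|\A^2_{\mathbf C}|$ taking closed points to closed points. It is not algebraic, since the diagonal has dense image.
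\end{example}

\begin{prop}
Let $k$ and $k'$ be countable algebraically closed fields. There is a continuous constructible bijection $\phi:|\A^2_k|\to|\A^2_{k'}|$. Since the characteristics may differ, statement {\bf B} fails over countable fields.
\end{prop}
\begin{proof}
We build $\phi$ in stages. At each stage we have matched finitely many closed points of the two planes, and finitely many irreducible curves $D_i\subset\A^2_k$ with irreducible curves $C_i\subset\A^2_{k'}$. We require that all points of $D_i\cap D_j$ and $C_i\cap C_j$ be matched for $i\neq j$, and that the matched points of $D_i$ go into $C_i$.

An unmatched point of either plane lies on at most one of the listed curves. We can match it with an unmatched point of the corresponding curve, or with one on no listed curve if it lies on none. All points are matched in this way.

To add a curve $D\subset\A^2_k$, first match the points of all $D\cap D_i$. Choose a new irreducible curve $C$ through the images of the matched points of $D$. Then match the points of all $C\cap C_i$, which uses no further points of $D$, and add the pair $(D,C)$.

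To add a curve $C\subset\A^2_{k'}$, first match the points of all $C\cap C_i$. Then pair $C$ with a component $D$ of $V(1+h)$, where $h$ is a nonconstant polynomial vanishing on all the $D_i$ and all matched points.

In countably many steps we match all closed points and all irreducible curves, and we match the generic points. Once a pair $(D,C)$ is listed, a newly matched point lies on $D$ exactly when its image lies on $C$. So $\phi(D)$ is cofinite in $C$, and $\phi^{-1}(C)$ is the union of $D$ and a finite set of closed points. Hence $\phi$ is continuous and constructible.
\end{proof}

\end{document}
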